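# The Ricci continuity path and the uniformization of three-manifolds of positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** One step of the Ricci iteration, with the time step treated as a parameter, defines a continuity path for the Einstein equation. We solve this path on every closed orientable three-manifold for an explicit range of time steps. Suppose the initial metric has positive scalar curvature and contains no embedded minimal sphere or projective plane. Then the path is solvable for all time steps and ends at a metric of constant curvature, with respect to which the identity map is harmonic. We give two applications. One is a sharp systolic inequality under a scalar curvature bound: for example, every metric with $R\ge6$ on the Poincaré sphere has systole at most $\pi/5$. The other is a proof of the classification of three-manifolds of positive scalar curvature that does not use the Ricci flow.

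**Contents**

1. Introduction
2. Constructing Einstein metrics by discretization
3. The Ricci continuity path
4. Two Bochner inequalities
5. A priori estimates
6. Solving the path
7. Some applications

## 1 Introduction

Rubinstein [R] proposed to attack elliptic existence problems in geometry by discretizing the associated flows in time. A backward Euler step is itself an elliptic equation. Letting the length of the step grow from zero to infinity joins the initial datum to the equation one wishes to solve. In this article we carry out this proposal for the Einstein equation on three-manifolds.

In Kähler geometry each step is a scalar Monge–Ampère equation. In Riemannian geometry it is a system, and the first difficulty is to keep the unknown metric from degenerating. We show that in dimension three an algebraic condition, a triangle inequality, is preserved along the path. Only the scalar curvature of the initial metric enters the proof. We then show that any remaining degeneration produces an embedded minimal sphere or projective plane of the *initial* metric. The stable ones can be removed by surgery before the path is started, and the others then occur only on $S^3$ and $\mathbb RP^3$.

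The simplest example already shows the role of such spheres. Let $h$ be a product metric on $S^2\times S^1$ whose round factor has area $A$. Look for a product metric $g$ and a constant $\Lambda$ with $\operatorname{Ric}g=\Lambda g+h/\tau$. The circle direction forces $\Lambda<0$, and integration over the sphere gives $4\pi=\Lambda\operatorname{Area}_g(S^2)+A/\tau$. So there is such a solution exactly when $\tau<A/4\pi$.

## 2 Constructing Einstein metrics by discretization

In this section we recall some background.

On a Fano manifold the path obtained from the Ricci iteration extends Aubin's path [A; R, §3]. It was used by Jeffres, Mazzeo and Rubinstein to construct Kähler–Einstein edge metrics [JMR]. Darvas and Rubinstein proved that the iteration converges when a Kähler–Einstein metric exists [DR], and Zhang treated constant scalar curvature [Z]. Outside Kähler geometry, the published results known to us concern symmetric metrics [PR, BPRZ] or small perturbations of special metrics [H2, BH]. The link between prescribed Ricci curvature and harmonic maps goes back to DeTurck–Koiso and Hamilton [DK, H2].

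In dimension three, Hamilton showed that a metric of positive Ricci curvature flows to a metric of constant curvature [H1]. Schoen–Yau and Gromov–Lawson restricted the topology of manifolds of positive scalar curvature [SY1, GL]. The identification of the summands with finite fundamental group required Perelman's Ricci flow with surgery [P].

Harmonic diffeomorphisms between closed surfaces exist in great generality [JS]. In dimension three the Jacobian of a harmonic homeomorphism may vanish [Wo]. Positive results are known for gradient maps, by Lewy and Gleason–Wolff [GW], and for quasiregular maps, by Kalaj–Zhu [KZ]. Proposition 4.1 below is analogous to the Gleason–Wolff theorem that $\log|\det\nabla^2u|$ is superharmonic for a harmonic function $u$ of three variables. A different relation between harmonic maps and scalar curvature is due to Stern [St].

**Setup and notation.** Throughout, $M$ is a closed, connected, oriented three-manifold, and $R_h$ is the scalar curvature of a smooth metric $h$.

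A *minimal sphere* is a minimal immersion $S^2\to(M,h)$ that is either an embedding or the double cover of an embedded projective plane. It is *stable* if its Jacobi operator on $S^2$ is nonnegative. We write $A(h)\in(0,\infty]$ for the infimum of the areas of minimal spheres. The systole $\operatorname{sys}(h)$ is the least length of a noncontractible loop.

## 3 The Ricci continuity path

In this section we define the path and state the main results.

**Definition 3.1.** *Given a metric $h$ and $\tau>0$, a time $\tau$ solution of the Ricci continuity path is a metric $g$ that satisfies, for some constant $\mu$,*
$$g=h+\tau\mu g-\tau\operatorname{Ric}g,\qquad \operatorname{Vol}(g)=\operatorname{Vol}(h).$$

This is the first step of the time $\tau$ Ricci iteration [R, Definition 3.1], with the volume playing the role of the Kähler class. With $c=1/\tau$ and $\Lambda=\mu-c$ the equation becomes
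$$\operatorname{Ric}g=\Lambda g+c\,h.\tag{1}$$
Rescaling $g$ only rescales $\Lambda$, and we use other normalizations when convenient. By the contracted Bianchi identity, (1) with $c>0$ implies that the identity map $\phi:(M,g)\to(M,h)$ is harmonic.

**Definition 3.2.** *Let $\sigma_1,\sigma_2,\sigma_3$ be the singular values of $d\phi$. We call $g$ admissible if at every point they are the side lengths of a nondegenerate triangle. The circumradius of this triangle is denoted by $\varrho$.*

**Theorem 3.3.** *Let $h$ be any metric on $M$. The Ricci continuity path has an admissible time $\tau$ solution whenever*
$$\tau R_h>-6\quad\text{and}\quad 4\pi\tau<A(h).$$
*For small $\tau$ it is unique, and it tends uniformly to $h$ as $\tau\to0$.*

Our main result concerns the end of the path.

**Theorem 3.4.** *Suppose that $R_h>0$ and that $(M,h)$ contains no minimal sphere. Then admissible solutions exist for all $\tau>0$. Every sequence of them with $\tau\to\infty$ has a subsequence converging in $C^\infty(M)$ to an admissible metric $g$ of constant positive curvature. The identity map $(M,g)\to(M,h)$ is harmonic. If $g$ is scaled to have curvature one, then*
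$$\int_MR_h\,\varrho^2\,dV_g\le2\operatorname{Vol}(g).\tag{2}$$

Thus $(M,h)$ is the image of a spherical space form under a harmonic diffeomorphism. If $M$ is not $S^3$ or $\mathbb RP^3$, it suffices to exclude *stable* minimal spheres (Lemma 7.2). In that case the theorem applies in particular to every metric of positive Ricci curvature.

**Remark 3.5.** Inequality (2) is sharp. If $g$ is the unit round metric on $SU(2)$ and $h$ is left-invariant with $R_h>0$, then the identity is harmonic and admissible, and $R_h=2/\varrho^2$.

**Remark 3.6.** We do not prove uniqueness for large $\tau$, nor convergence of the Riemannian Ricci iteration with a fixed time step.

## 4 Two Bochner inequalities

In this section $g$ is admissible, $\phi$ is harmonic, and (1) holds with $c\ge0$. The letters $i,j,k$ denote distinct elements of $\{1,2,3\}$. Put
$$m_i=\sigma_j+\sigma_k-\sigma_i>0,\qquad m_0=m_1+m_2+m_3,\qquad J=\sigma_1\sigma_2\sigma_3,$$
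$$P=m_0m_1m_2m_3=2\sum_{i<j}\sigma_i^2\sigma_j^2-\sum_i\sigma_i^4,\qquad f=\sum_{i=1}^3\frac1{m_i},\qquad w=f^{-1/11}.$$
Heron's formula gives $\varrho^2=J^2/P$. We will use the classical inequalities for a triangle
$$P\le3J^{4/3},\qquad|d\phi|^2=\sum\sigma_i^2\le9\varrho^2,\qquad\sigma_i\le2\varrho.\tag{3}$$

**Proposition 4.1.** *(i) With $\Delta=\Delta_g$ one has*
$$\tfrac14\Delta\log P\le\Lambda+c|d\phi|^2-(6c+R_h)\varrho^2.$$
*(ii) If $R_h\ge-6c$, then*
$$\Delta w\le\Big[C\big(|\Lambda|+|d\phi|^2\big)-\tfrac1{66}(6c+R_h)Jf\Big]w,$$
*where $C$ depends only on bounds for $c$ and the curvature of $h$.*

*Proof.* At a point choose orthonormal frames $e_i$ for $g$ and $\epsilon_i$ for $h$ with $d\phi(e_i)=\sigma_i\epsilon_i$. Let $b^a_{pq}$ be the components of $\nabla d\phi$. They are symmetric and trace-free in $p,q$. Let $\kappa_{ij}$ be the sectional curvature of $h$ on $\epsilon_i\wedge\epsilon_j$.

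Both $P$ and $w$ are smooth functions of $d\phi$. The claims are therefore algebraic inequalities depending continuously on $\sigma$, $b$ and $\kappa$, and we may assume that the $\sigma_i$ are distinct.

For $(i,j,k)$ cyclic define covectors $s_k(e_q)=b^i_{jq}+b^j_{iq}$ and $a_k(e_q)=b^i_{jq}-b^j_{iq}$. We have $e_q\sigma_i=b^i_{iq}$. The Bochner formula for $d\phi$ and the second variation formula for singular values give
$$\Delta\sigma_i=\sigma_i\zeta_i+\sum_{j\ne i}\Big(\frac{|s_k|^2}{2(\sigma_i-\sigma_j)}+\frac{|a_k|^2}{2(\sigma_i+\sigma_j)}\Big),\qquad\zeta_i=\Lambda+c\sigma_i^2-\sum_{j\ne i}\kappa_{ij}\sigma_j^2 .$$
Writing $Z_\alpha$ for the terms that involve the $\zeta_i$, we obtain
$$\Delta m_i=Z_i+\frac{2|a_i|^2}{m_0+m_i}+\frac{2|s_k|^2}{m_i-m_j}+\frac{2|s_j|^2}{m_i-m_k},\qquad\Delta m_0=Z_0+\sum_i\frac{2|a_i|^2}{m_0+m_i}.\tag{4}$$
The symmetries of $b$ give
$$|a_i(e_i)|=|s_j(e_j)-s_k(e_k)|,\quad|a_i(e_j)|=|s_j(e_i)+e_km_i|,\quad s_j(e_k)+s_k(e_j)=e_im_i.\tag{5}$$

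(i) We have $\sigma_i\,\partial P/\partial\sigma_i=4\sigma_i^2(\sigma_j^2+\sigma_k^2-\sigma_i^2)$. Hence the $\zeta_i$ contribute to $\Delta\log P$ exactly
$$4\Lambda+4c|d\phi|^2-4(6c+R_h)J^2/P.$$
By (4) the remaining terms are
$$Q=-\sum_{\alpha=0}^3|\nabla\log m_\alpha|^2+2\sum_i\frac{|a_i|^2}{m_0m_i}-2\sum_i\frac{|s_i|^2}{m_jm_k}.$$
We show that $Q\le0$.

Put $x_i=s_i(e_i)$. By (5) and Lagrange's identity, the components $a_i(e_i)$ and $s_i(e_i)$ contribute
$$2\sum_i\frac{(x_j-x_k)^2}{m_0m_i}-2\sum_i\frac{x_i^2}{m_jm_k}=-\frac2P\Big(\sum_im_ix_i\Big)^2\le0 .$$

The other components fall into three blocks, related by permutation of the indices. For the first, put $\ell_\alpha=e_1\log m_\alpha$, $p_2=s_3(e_2)/m_2$ and $p_3=s_2(e_3)/m_3$. By (5) this block is
$$Q_1=-\sum_\alpha\ell_\alpha^2+2\sum_{i=2,3}m_i\Big(\frac{(p_i+\ell_i)^2}{m_0}-\frac{p_i^2}{m_1}\Big).$$
Let $n=m_2+m_3$, and let bars denote averages over $i=2,3$ with weights $m_i/n$. Then $n\bar p=m_1\ell_1$ by (5), and so $n(\bar p+\bar\ell)=m_0\ell_0$. Split $p_i$ and $\ell_i$ into means and deviations, and apply $(x+y)^2/m_0\le x^2/m_1+y^2/n$ to the deviations. This gives
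$$Q_1\le-\sum_\alpha\ell_\alpha^2+\frac2n\big(m_0\ell_0^2-m_1\ell_1^2\big)+2\big(\overline{\ell^2}-\bar\ell^{\,2}\big).$$
If $z=\alpha x+\beta y$ with $\alpha+\beta=1$, then $\alpha x^2+\beta y^2=z^2-(z-x)(z-y)$. Apply this to $z=\bar\ell$, once with the weights $m_0/n,-m_1/n$ and once with $m_2/n,m_3/n$. We find
$$Q_1\le-(\ell_0+\ell_1-\bar\ell)^2-(\ell_2+\ell_3-\bar\ell)^2\le0 .$$

(ii) By (4),
$$\Delta f=\sum_i\frac1{m_i^2}\Big(\frac{2|\nabla m_i|^2}{m_i}-Z_i-\frac{2|a_i|^2}{m_0+m_i}+\frac{2|s_k|^2}{m_j}+\frac{2|s_j|^2}{m_k}\Big).$$
By (5) and the Cauchy–Schwarz inequality,
$$\frac{a_i(e_i)^2}{m_0+m_i}\le\frac{s_j(e_j)^2}{m_k}+\frac{s_k(e_k)^2}{m_j},\qquad\frac{a_i(e_j)^2}{m_0+m_i}\le\frac{s_j(e_i)^2}{m_k}+\frac{(e_km_i)^2}{2m_i+m_j}.$$
Therefore
$$\Delta f\ge\sum_i\beta_i\frac{|\nabla m_i|^2}{m_i^3}-\sum_i\frac{Z_i}{m_i^2},$$
where $\beta_i=4/3$ for the least $m_i$ and $\beta_i=1$ for the other two. Since $\sum1/(\beta_im_i)\le\frac{11}{12}f$, the first sum is at least $\frac{12}{11}|\nabla f|^2/f$. Hence
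$$\Delta w\le\frac w{11f}\sum_i\frac{Z_i}{m_i^2}.$$
Let $(t_1,t_2,t_3)$ be $(\sigma_1,\sigma_2,\sigma_3)$ with the sign of $\sigma_i$ reversed, so that $\sum t_p=m_i$ and $t_1t_2t_3=-J$. Then
$$Z_i=m_i\Big(\Lambda+c\sum_pt_p^2-\sum_{p<q}(c+\kappa_{pq})t_pt_q\Big)-\tfrac12(6c+R_h)J .$$
The claim follows, because $\sum m_i^{-2}\ge f^2/3$. ∎

## 5 A priori estimates

In this section we prove the following compactness result.

**Proposition 5.1.** *Let $h_j\to h$ smoothly and $0<c_j\to c\ge0$. Assume that $R_h>-6c$ and that $(M,h)$ has no minimal sphere $S$ with $c\operatorname{Area}(S)\le4\pi$. Let $g_j$ be admissible solutions of $\operatorname{Ric}g_j=\Lambda_jg_j+c_jh_j$. Then, after rescaling, a subsequence converges in $C^\infty(M)$ to an admissible metric.*

We pass to subsequences without comment.

### 5.1 Local limits

Scale $g_j$ so that $\max|d\phi_j|=1$. Proposition 4.1(i) at a minimum of $P$ gives $\Lambda_j\ge-c_j$. The Bochner formula at a maximum of $|d\phi_j|$ gives $\Lambda_j\le C$. We may thus assume $\Lambda_j\to\Lambda$. Since the dimension is three, the curvature of $g_j$ is bounded.

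Pull $g_j$ and $\phi_j$ back to a ball of fixed radius by the exponential map at any points $y_j$. In harmonic coordinates, (1) and the harmonic map equation form an elliptic system, so all derivatives are bounded. We obtain a smooth *local limit* $(g,\phi)$. Here $\phi$ is harmonic, $\operatorname{Ric}g=\Lambda g+c\phi^*h$, and the $\sigma_i$ satisfy the weak triangle inequalities.

If the injectivity radius at $y_j$ tends to zero, we call the limit *collapsed*. In that case the local limit has a nonzero Killing field $Z$ with $d\phi(Z)=0$. Moreover, the pointed Gromov–Hausdorff limit is locally the quotient of local limits by isometry pseudogroups whose Lie algebras consist of such fields [F].

If $\min P_j$ is bounded below, then by (3) so are the $\sigma_i$. The local inverses of $\phi_j$ then have bounded derivatives, and the proposition follows. So assume that $\min P_j=P_j(x_j)\to0$. We will derive a contradiction.

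We first claim that
$$P_j(y_j)\to0\quad\Longrightarrow\quad J_j\to0\ \text{ uniformly on }B(y_j,r),\text{ for every }r.\tag{6}$$
Indeed $w_j(y_j)\to0$ and $\Delta w_j\le Cw_j$. The weak Harnack inequality and equicontinuity, applied along chains of balls, show that $w_j\to0$ uniformly on $B(y_j,r)$. That is, $f_j\to\infty$ there. Multiplying Proposition 4.1(ii) by $\eta^2/w_j$, with $\eta$ a cutoff function on a pulled-back ball, gives $\int J_jf_j\eta^2\le C$. This proves (6). By (3), its hypothesis holds whenever $J_j(y_j)\to0$.

Local limits and (6) are also available after any further rescaling for which $\Lambda_j$ stays bounded and $|d\phi_j|$ stays bounded on bounded balls.

Since $\int J_j\,dV_{g_j}=\operatorname{Vol}(h_j)$, (6) shows that $\operatorname{diam}(g_j)\to\infty$. Hence $\Lambda\le0$ by Myers' theorem.

Consider a local limit with $J\equiv0$. Where $d\phi\ne0$ its singular values are $(\sigma,\sigma,0)$. Let $\xi$ be a unit field spanning $\ker d\phi$. The stress tensor $\frac12|d\phi|^2g-\phi^*h=\sigma^2\xi\otimes\xi$ is divergence-free, so
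$$\nabla_\xi\xi=0,\qquad\operatorname{div}(\sigma^2\xi)=0.\tag{7}$$
Planes containing $\xi$ have curvature $\Lambda/2$, and $\xi^\perp$ has curvature $\Lambda/2+c\sigma^2$.

Let $\Pi_j\subset TM$ be the plane spanned by the two largest singular directions of $d\phi_j$, where it is defined.

**Lemma 5.2.** *Let $\psi:S^2\to(M,h)$ be harmonic and nonconstant. Suppose that near each point outside a countable set, $\psi$ is a $C^1$ limit of maps $\psi_j$ such that $\Pi_j\circ\psi_j$ converges uniformly to the tangent planes of $\psi$. Then $(M,h)$ contains a minimal sphere of area at most that of $\psi$.*

*Proof.* The map $\psi$ is a branched minimal immersion. Suppose two of its sheets crossed transversally. The approximating discs would then meet. At a common point $\Pi_j$ would be close to two different planes, which is impossible.

Two minimal sheets through one point either coincide or cross transversally nearby. Near a branch point the surface is a multivalued graph, whose sheets must meet and therefore coincide. So the image is an embedded minimal surface, branched covered by $S^2$. It is thus a sphere or a projective plane, and in the latter case $\psi$ lifts to the double cover. ∎

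### 5.2 The case $\Lambda<0$

Here $c>0$. Write $\Lambda=-2k^2$.

In a local limit with $J\equiv0$, let $Y\perp\xi$ be invariant under the flow of $\xi$. By (7), $Y$ is a Jacobi field with $Y''=k^2Y$. Also $\sigma|Y|=|d\phi(Y)|$ is constant along the flow line. Hence $\sigma$ cannot vanish in finite time, and
$$\sigma(t)^{-1}+\sigma(-t)^{-1}\ge2\cosh(kt)\,\sigma(0)^{-1}.\tag{8}$$
This has two consequences.

- The time $t$ flow of $\xi$ has Jacobian $\sigma(0)^2/\sigma(t)^2$, by (7). So in one of the two directions its Jacobian is at least $\cosh^2kt$.
- A local limit with $\phi$ nonconstant is never collapsed. Otherwise $Z$ would be tangent to $\xi$ and would preserve $\sigma$, contrary to (8).

Put $\delta^2=|\Lambda|/3c$, $V_j=\operatorname{Vol}(g_j)$ and $U_j^\varepsilon=\{|d\phi_j|\ge\delta,\ J_j\le\varepsilon\}$. Fix $t>0$. By (6) and compactness of local limits, the following holds for small $\varepsilon$ and large $j$. The flow of the least singular direction of $d\phi_j$ is defined for time $t$ in both directions from every point of $U_j^\varepsilon$, and in one of them its Jacobian is at least $\frac12\cosh^2kt$. This flow is injective on the double cover that orients the line field. Therefore
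$$\operatorname{Vol}(U_j^\varepsilon)\le4V_j/\cosh^2kt.\tag{9}$$

Integrating Proposition 4.1(i) shows that the mean of $|d\phi_j|^2$ is at least $|\Lambda_j|/c_j\ge2\delta^2$. Hence
$$\delta^2V_j\le\operatorname{Vol}\{|d\phi_j|\ge\delta\}\le\operatorname{Vol}(U_j^\varepsilon)+\operatorname{Vol}(h_j)/\varepsilon .$$
Taking $t$ large in (9), we see that $V_j$ is bounded.

At the minimum point $x_j$ of $P_j$, Proposition 4.1(i) gives $|d\phi_j|^2\ge2\delta^2$. So the local limit at $x_j$ is not collapsed. By (6), a ball about $x_j$ of definite volume lies in $U_j^\varepsilon$, for every $\varepsilon$ and all large $j$. This contradicts (9) for large $t$.

### 5.3 The case $\Lambda=0$, $c>0$

Call a pointed limit of rescalings of $(M,g_j,\phi_j)$ a *blow-up* if it is complete and noncompact, satisfies $\operatorname{Ric}=c\phi^*h$, and has $d\phi$ bounded and not identically zero. The limit at maximum points of $|d\phi_j|$ is a blow-up. Further rescaled limits of a blow-up are again limits of the $g_j$, by a diagonal argument.

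We show that in each of the following three situations there is a harmonic sphere of area at most $4\pi/c$.

*(a) A blow-up is collapsed.* By unique continuation $d\phi\ne0$ on a dense open set, and there $Z$ is a multiple of $\xi$. By (7), $\nabla_ZZ=-\frac12\nabla|Z|^2$ is both parallel and orthogonal to $Z$. So $|Z|$ is constant, and $|\nabla Z|^2=\operatorname{Ric}(Z,Z)=0$.

The local limits thus split off the direction $Z$. The blow-up is a complete two-dimensional orbifold $\Sigma$, with a harmonic map $\psi:\Sigma\to M$ satisfying $c\,\psi^*h=K_\Sigma g_\Sigma$. Pass to the oriented double cover if necessary. Since $K_\Sigma\ge0$ and $K_\Sigma\not\equiv0$, the theorems of Gauss–Bonnet and Cohn-Vossen–Huber [Hu] show that $\Sigma$ is conformally $S^2$ or $\mathbb C$, and that $\int K_\Sigma\le4\pi$. By removal of singularities [SU], $\psi$ is a harmonic sphere of area at most $4\pi/c$.

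*(b) The universal cover of a noncollapsed blow-up is a product $\Sigma\times\mathbb R$.* The Ricci curvature vanishes along $\mathbb R$, so $\phi$ factors through $\Sigma$. We conclude as in (a).

*(c) A noncollapsed blow-up $N$ is diffeomorphic to $\mathbb R^3$ and satisfies $|d\phi|\le C/r$*, where $r$ is the distance from a point. By a theorem of Reiris [Re, Theorem 1], a complete metric on $\mathbb R^3$ with $\operatorname{Ric}\ge0$ and $|\operatorname{Ric}|\le C/r^2$ has cubic volume growth. A tangent cone at infinity is therefore a metric cone [CC1], and the convergence is smooth away from the vertex.

The link $\Sigma$ is orientable with $K_\Sigma\ge1$, so it is a sphere. The radial Ricci curvature of a cone vanishes, so the limit map factors through a harmonic map $\psi:\Sigma\to M$ with $c\,\psi^*h=(K_\Sigma-1)g_\Sigma$. Its area is less than $4\pi/c$. If $\psi$ were constant, the cone would be $\mathbb R^3$ and $N$ would be flat by Bishop–Gromov, which it is not.

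In each situation Lemma 5.2 applies, with $\psi_j$ the restrictions of the converging maps $\phi_j$ to discs orthogonal to $\xi$. This contradicts the hypothesis of Proposition 5.1. It remains to show that one of the three situations occurs.

Suppose that none does. By (6), a blow-up $N$ has either $J>0$ everywhere or $J\equiv0$. In the first case $\operatorname{Ric}>0$, and $N\cong\mathbb R^3$ by Schoen–Yau [SY1]. In the second case the sectional curvature is nonnegative, and $N\cong\mathbb R^3$ by the soul theorem, since (b) fails. As (c) fails, $r|d\phi|$ is unbounded on $N$.

The usual point selection gives points $y_l\to\infty$ such that, with $\lambda_l=|d\phi|(y_l)$, we have $\lambda_lr(y_l)\ge2l$ and $|d\phi|\le2\lambda_l$ on $B(y_l,l/\lambda_l)$. Rescaling by $\lambda_l$ yields a blow-up $N'$. Since $\int_NJ\le\operatorname{Vol}(h)$, we have $J\equiv0$ on $N'$, so $N'$ has nonnegative sectional curvature. Repeat the selection on $N'$. By Toponogov's theorem the resulting blow-up contains a line, and therefore splits. This is (b), a contradiction.

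### 5.4 The case $c=0$

Now $R_h>0$. Integrating Proposition 4.1(i) and using (3) gives
$$9\Lambda_j\operatorname{Vol}(g_j)\ge\int(R_{h_j}-3c_j)|d\phi_j|^2\,dV_{g_j}.\tag{10}$$
So $\Lambda_j>0$ for large $j$. Hence $\Lambda=0$, and the universal cover $\tilde M$ is compact.

The limits are now flat, and their curvature no longer controls the energy of $\phi$. The following estimate takes its place.

**Lemma 5.3.** *If $g_j$ is rescaled so that $\Lambda_j=2$, then $\operatorname{Vol}(\tilde M,g_j)\ge2\pi^2-Cc_j$.*

*Proof.* We work on $\tilde M$ and drop the index $j$. The volume $V$ is at most $2\pi^2$, and $\int|d\phi|^2\le CV$ by (10). On $T\tilde M\oplus\mathbb R$ consider the metric connection
$$D_X(Y,u)=\big(\nabla_XY+uX,\ Xu-g(X,Y)\big).$$
Its curvature is the difference between the curvature of $g$ and that of the unit sphere. On $e_1\wedge e_2$ this has size $\frac c2|\sigma_1^2+\sigma_2^2-\sigma_3^2|$, which is at most $c\,\sigma_1\sigma_2$ by admissibility. Thus the curvature of $D$ is $O(c)$ *when two-forms are measured with $h$*.

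Cover $(\tilde M,h)$ by finitely many convex balls. Transport an orthonormal frame along fixed paths to their centers, and then radially. Since $\tilde M$ is simply connected, the transition matrices are $O(c)$-close to the identity in $C^1(h)$. Patching and orthonormalizing gives an isometric trivialization $\iota:T\tilde M\oplus\mathbb R\to\mathbb R^4$ whose connection form has $h$-norm $O(c)$. The map $\Phi=\iota(0,1):\tilde M\to S^3$ then satisfies
$$d\Phi(X)=\iota(X,0)+O(c|X|_h).\tag{11}$$
Taking determinants and integrating, with the appropriate orientation,
$$|2\pi^2\deg\Phi-V|\le C\int\big(c|d\phi|+c^2|d\phi|^2+c^3J\big)\le Cc .$$
It remains to exclude degree zero, that is, $V\to0$ along a subsequence.

Let $\nu_j$ be the normalized volume measure. For $u\in C^\infty(S^3)$ define a vector field $Y$ by $\iota(Y,0)=(\nabla u)\circ\Phi$. By (11),
$$\operatorname{div}Y=(\Delta_{S^3}u)\circ\Phi+O(c|d\phi|).$$
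Integration shows that $\Phi_*\nu_j$ tends to the uniform measure on $S^3$.

By (11) again, $|\Phi(x)-\Phi(y)|\le d_g(x,y)+Cc\,L(x,y)$, where $L$ is the $h$-length of a minimizing $g$-geodesic from $x$ to $y$. By the segment inequality [CC1], the mean of $L$ is bounded. So a measured Gromov–Hausdorff limit satisfies $\nu\otimes\nu\{d<s\}\le Cs^3$ for all $s>0$. By Frostman's criterion it has Hausdorff dimension at least three. But if $V\to0$ this dimension is at most two [CC2, Theorem 3.1]. ∎

Return to the normalization $\max|d\phi_j|=1$, and center $\tilde M$ at a maximum point. By Lemma 5.3 and Bishop–Gromov, every ball has at least $1-Cc_j$ times the volume of the corresponding ball of constant curvature $\Lambda_j/2$. So the limit is $\mathbb R^3$, with a nonconstant harmonic map $\phi:\mathbb R^3\to M$.

In polar coordinates let $\mathrm{sn}^2(r)$ be the volume density of the model space and $\Theta\,\mathrm{sn}^2$ that of $g_j$. The Riccati inequality and (1) give
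$$\partial_r\big(\mathrm{sn}^2\,\partial_r\log\Theta\big)\le-c_j\,\mathrm{sn}^2\,|\partial_r\phi_j|^2 .$$
Fix $\rho>0$. For large $j$ and $2\rho\le r\le3\rho$ it follows that
$$\log\Theta(r)\le-\frac{c_j}3\int_0^\rho s\,|\partial_s\phi_j|^2\,ds .$$
Moreover $\Theta\le1$ and $\Theta\to1$ uniformly on $B_{3\rho}$. Comparing with the lower bound for $\operatorname{Vol}(B_{3\rho})$, the factors $c_j$ cancel. Together with the monotonicity identity for harmonic maps on $\mathbb R^3$, this gives
$$\frac1\rho\int_{B_\rho}|d\phi|^2=2\int_{B_\rho}\frac{|\partial_r\phi|^2}r\le C,$$
with $C$ independent of $\rho$.

The maps $\phi(\rho\,\cdot)$ therefore converge weakly along a sequence $\rho\to\infty$. There are two possibilities.

- The convergence is strong in $W^{1,2}_{\rm loc}$. Then the limit is the radial extension of a nonconstant harmonic sphere, and the convergence is smooth away from the origin.
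- Energy concentrates. Then, by the construction in [L, Lemma 3.1], suitable rescalings converge smoothly on compact subsets of $\mathbb R^2\times(-1,1)$ to a nonconstant harmonic map of finite energy on $\mathbb R^2$, independent of the last variable. This map extends to $S^2$.

In both cases Lemma 5.2 produces a minimal sphere in $M$. This contradiction completes the proof of Proposition 5.1. ∎

## 6 Solving the path

In this section we prove Theorems 3.3 and 3.4 by a parity argument. We write $T$ for the tensor $ch$ or for a smooth perturbation of it.

We first fix the gauge, by a variant of DeTurck's method [De]. Let $B_gv=\operatorname{div}_gv-\frac12d\operatorname{tr}_gv$. Choose a background metric $\bar g$ and a constant $\beta>\max|\operatorname{Ric}\bar g|$. For $g$ near $\bar g$ and a small vector field $X$, put $\chi=\exp X$ and $G=B_{\bar g}g-\beta\,\bar g(X,\cdot)$. Define
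$$\mathcal E_1=\operatorname{Ric}g-\Lambda g-\chi^*T-\tfrac12\mathcal L_{G^\sharp}g,\qquad\mathcal E_2=B_g(\chi^*T)+\tfrac\beta2G .$$
The system $\mathcal E=(\mathcal E_1,\mathcal E_2)$ in $(g,X)$ is elliptic of index zero, since its principal part consists of Laplacians. The Bianchi identity gives
$$B_g\mathcal E_1+\mathcal E_2=-\tfrac12(\Delta+\operatorname{Ric}-\beta)G.\tag{12}$$
Thus $\mathcal E=0$ forces $G=0$, and then $\chi_*g$ solves $\operatorname{Ric}=\Lambda g+T$. Conversely, every solution close to $\bar g$ arises in this way from a unique small $X$, because the linearization of $G$ along diffeomorphisms is the invertible operator $\Delta+\operatorname{Ric}-\beta$.

**Lemma 6.1.** *For all large $c$, equation (1) has exactly one admissible solution up to scale, and the same holds for all metrics in a $C^\infty$ neighborhood of $h$. The volume-normalized solution tends uniformly to $h$ as $c\to\infty$.*

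*Proof.* Regard $T=ch$ as the target metric, so that the coefficient in (1) becomes one. Its sectional curvature is at most $\varepsilon=O(1/c)$ in absolute value. The derivatives of its curvature are small and its injectivity radius is large.

At a maximum of the largest singular value $\sigma_1$, the Bochner formula gives $\Lambda+(1-2\varepsilon)\sigma_1^2\le0$. So we may scale to $\Lambda=-1$, and then all $\sigma_i\le1+O(\varepsilon)$. At a minimum of $P$, Proposition 4.1(i) and (3) give $|d\phi|^2\ge3/(1+2\varepsilon)$. All $\sigma_i$ are therefore $1+O(\varepsilon)$ at that point, so $P\ge3-O(\varepsilon)$ everywhere. By (3), $J\ge1-O(\varepsilon)$. Hence $\sigma_i=1+O(\varepsilon)$ everywhere.

By the local estimates of §5.1 and interpolation, every admissible solution is close to $T$ in each $C^k(T)$. Take $\bar g=T$, $\beta=2$ and $\Lambda=-1$. Then $\mathcal E(T,0)$ is small, and up to small terms its linearization is
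$$(v,X)\mapsto\big(-\tfrac12(\Delta-2)v,\ (\Delta-2)X\big).$$
This operator is invertible on Hölder spaces, uniformly in $c$. The inverse function theorem gives existence and uniqueness. ∎

*Proof of Theorem 3.3.* Let $c_1=1/\tau$, and let $c_0>c_1$ be as large as Lemma 6.1 requires. By Proposition 5.1, the set $K$ of volume-normalized admissible solutions with $c\in[c_1,c_0]$ is compact.

Add the unknown $\Lambda$ and the volume equation to $\mathcal E=0$. The index is still zero. At a point of $K$, the linearization attains all smooth data if $T$ is also allowed to vary. Indeed, match the volume by scaling $g$, choose $X$ so that $G$ is the form dictated by (12), and choose the variation of $T$ to satisfy the first equation. The second equation then follows from (12).

By compactness, variations of $T$ in one finite-dimensional space $E$ of smooth tensors suffice along all of $K$. The solutions near $K$ with $T=ch+e$, $c\in[c_1,c_0]$, $e\in E$, therefore form a manifold of dimension $\dim E+1$, with boundary at $c=c_0$ and $c=c_1$. By Proposition 5.1, for small $e$ all admissible solutions lie in a fixed compact neighborhood of $K$ in this manifold.

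By Sard's theorem, for generic small $e$ these solutions form a compact one-manifold with boundary. It has exactly one boundary point at $c=c_0$, so it has one at $c=c_1$. Let $e\to0$ and apply Proposition 5.1. The last assertion of the theorem is Lemma 6.1. ∎

*Proof of Theorem 3.4.* Existence is Theorem 3.3, and convergence is Proposition 5.1 with $c=0$. The limit is Einstein, hence of constant curvature, and the identity remains harmonic. Integrating Proposition 4.1(i) gives $\int R_h\varrho^2\,dV_g\le\Lambda\operatorname{Vol}(g)$. So $\Lambda>0$, and (2) is the case $\Lambda=2$. ∎

## 7 Some applications

In this section we apply Theorem 3.4 to arbitrary metrics of positive scalar curvature.

### 7.1 Removing stable minimal spheres

The caps used below are modeled on the collars of Mantoulidis and Schoen [MS]. The additional point is that they create no new stable spheres.

**Proposition 7.1.** *Let $R_h>R_0>0$ and $\theta>0$. There is a closed oriented Riemannian three-manifold $(\hat M,\hat h)$, possibly disconnected, with the following properties.*

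*(i) $M$ is a connected sum of the components of $\hat M$ and of copies of $S^2\times S^1$ and $\mathbb RP^3$.*

*(ii) $R_{\hat h}>R_0$, and $\hat M$ contains no stable minimal sphere.*

*(iii) If $\pi_1(M)\ne1$, then $\operatorname{sys}(\hat h)\ge(1-\theta)\operatorname{sys}(h)$.*

*Proof.* When the scalar curvature exceeds $R_0$, a stable minimal sphere has area at most $8\pi/R_0$ and diameter at most $CR_0^{-1/2}$ [SY2, GL]. Its second fundamental form is bounded in terms of the ambient sectional curvature nearby [RST].

Perturb $h$ so that no closed immersed minimal surface has a nonzero Jacobi field [Wh]. There are then finitely many stable minimal spheres, all strictly stable. Cut $M$ along a maximal disjoint family of them. The resulting manifold $M'$ has no stable minimal sphere in its interior. We attach a ball to each boundary sphere $\Sigma$, which gives (i). It remains to construct the metric.

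Foliate an immersed neighborhood of $\Sigma$ in $M$ by the graphs of $t$ times the first Jacobi eigenfunction, with $t>0$ on the side of $M'$. Using orthogonal trajectories, write $h=u_t^2dt^2+\gamma_t$ for $|t|\le t_0$. Strict stability gives $\partial_t\log dA_t=t\alpha$ with $\alpha>0$.

For any family $(\gamma_t,u_t)$ put
$$H=u^{-1}\partial_t\log dA_t,\qquad\mathcal R=2K_\gamma-2\Delta_\gamma u/u .$$
The scalar curvature of $u^2dt^2+\gamma_t$ is $R_1=\mathcal R-2u^{-1}\partial_tH-H^2-|\mathrm{II}|^2$. For a positive function $\lambda(t)$, the scalar curvature of $\lambda^{-1}u^2dt^2+\gamma_t$ is therefore
$$R_\lambda=(1-\lambda)\mathcal R+\lambda R_1-\lambda'H/u.\tag{13}$$

*The collar.* For small $\varepsilon$ choose a smooth function $q$ with $q=t$ for $t\ge\varepsilon$, $q=\varepsilon/2$ for $t\le0$, and $0\le q'\le1$. Change $\gamma_t$ conformally for $t\le\varepsilon$ so that $\partial_t\log dA_t=q\alpha$. This changes $\mathcal R$, $H$ and $\mathrm{II}$ by $O(t_0)$, and increases $\partial_tH$ by at most $O(t_0)$.

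Fix $t_0$ small. Then on $|t|\le t_0$ both $\mathcal R$ and $R_1$ exceed $R_0$ by a margin independent of $\varepsilon$, and $H>0$. Moreover $H=O(\varepsilon)$ for $t\le0$, and the metrics are bounded in $C^2$ independently of $\varepsilon$.

*The cap.* Suppose $(\gamma,u)$ has $\mathcal R>0$, and write $\gamma=e^{2v}\gamma_*$ with $\gamma_*$ round of curvature one. Along the path $(e^{2sv}\gamma_*,u^s)$, $0\le s\le1$, we have
$$\mathcal R_s\,dA_s\ge2(1-s)\,dA_*+s\,\mathcal R\,dA>0 .$$
So the family continues smoothly below $t=-t_0$, with $\mathcal R>0$, until it is round with $u=1$. Multiply this continuation of $\gamma_t$ by a function of $t$ that decreases fast enough as $t$ decreases. We obtain a family on $(-1,t_0]$ with $H>0$ and $\mathcal R>R_0$. We arrange that $u=1$ and $\gamma_t=r^2\gamma_*$ for $r=1+t\le2r_0$, where $8r_0^2R_0<1$.

*The lapse.* Choose a smooth function $\lambda\in(0,1]$ as follows.

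- For $t\ge0$, $\lambda=1$.
- On $[-2t_0/3,-t_0/3]$, $\lambda$ is a constant so small that the width of this part exceeds the diameter bound above, and also $\operatorname{sys}(h)$ if $\pi_1(M)\ne1$. On $t\ge-2t_0/3$, $\lambda$ does not depend on $\varepsilon$.
- On $[-1+2r_0,-t_0]$, $\lambda$ is a constant so small that (13) exceeds $R_0$.
- On $[-t_0,0]$, $|\lambda'|\le C/t_0$.
- For $r\le2r_0$, $\lambda$ is nonincreasing in $r$, and $\lambda=1-r^2/r_0^2$ for $r\le r_0/2$.

The metric closes up smoothly at $r=0$. For $r\le2r_0$ we have $R_\lambda\ge2(1-\lambda)/r^2>R_0$. On $[-t_0,0]$ the last term of (13) is $O(\varepsilon/t_0)$. So for small $\varepsilon$ the resulting metric $\hat h_\varepsilon$ has scalar curvature greater than $R_0$.

*No stable spheres.* Suppose that $\hat h_\varepsilon$ has a stable minimal sphere $S_\varepsilon$ for a sequence $\varepsilon\to0$. Since $H>0$, the maximum principle shows that $S_\varepsilon$ is not contained in any of the balls $\{t<t_0\}$. By the diameter bound it stays a definite distance from $\{t\le-2t_0/3\}$.

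Outside that set the metrics have bounded curvature. They converge in $C^{1,\alpha}$ to a $C^{1,1}$ metric in which every leaf with $t\le0$ is minimal. By the area and curvature bounds, $S_\varepsilon$ subconverges to a connected immersed minimal surface $S$ that is not contained in any $\{t<t_0\}$.

If $S$ met $\{t\le0\}$, then at a minimum of $t$ it would touch a minimal leaf from one side. It would coincide with that leaf, which is impossible. So for small $\varepsilon$, $S_\varepsilon$ lies in the part of the interior of $M'$ where $\hat h_\varepsilon=h$. This contradicts the choice of $M'$ and proves (ii).

*The systole.* A noncontractible loop in $\hat M$ is not contained in one of the balls $\{t<t_0\}$. If it is shorter than $\operatorname{sys}(h)$, it therefore avoids $\{t\le-2t_0/3\}$. The complement of that set immerses into $M$, injectively on fundamental groups, and there $\hat h_\varepsilon\ge(1-Ct_0)h$. Taking $t_0$ and the initial perturbation small gives (iii). ∎

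**Lemma 7.2.** *If $(M,h)$ has a minimal sphere but no stable minimal sphere, then $M$ is diffeomorphic to $S^3$ or $\mathbb RP^3$.*

*Proof.* Remove a thin neighborhood of the sphere, bounded by graphs of its first Jacobi eigenfunction. By instability the complement has strictly mean convex boundary. In a compact manifold with such a boundary and no stable minimal sphere, every embedded sphere bounds a ball, by the isotopy minimization theorem of Meeks, Simon and Yau [MSY]. So each component of the complement is a ball. ∎

### 7.2 The topology of positive scalar curvature

The following statement is due to Perelman [P], and for positive Ricci curvature to Hamilton [H1]. Only the proof is new. It uses neither the Ricci flow nor the Poincaré conjecture.

**Corollary 7.3.** *A closed orientable three-manifold of positive scalar curvature is a connected sum of spherical space forms and copies of $S^2\times S^1$.*

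*Proof.* Apply Proposition 7.1. By Lemma 7.2, each component of $\hat M$ is $S^3$ or $\mathbb RP^3$, or has no minimal sphere. In the last case it is a spherical space form by Theorem 3.4. ∎

This does not reprove the Poincaré conjecture itself, since positive scalar curvature is assumed.

### 7.3 Sharp systolic inequalities

Bray, Brendle, Eichmair and Neves proved that a metric on $\mathbb RP^3$ with $R\ge6$ has systole at most $\pi$ [BBEN]. Their proof uses an area-minimizing projective plane, and no other spherical space form contains a projective plane. Inequality (2) gives the following.

**Theorem 7.4.** *Let $\Gamma$ be a finite group of unit quaternions, and let $h$ be any metric on $S^3/\Gamma$ with $R_h\ge6$.*

*(i) If $\Gamma$ is the quaternion group of order eight, or the binary tetrahedral, octahedral or icosahedral group, then $\operatorname{sys}(h)$ is at most $\pi/2$, $\pi/3$, $\pi/4$ or $\pi/5$, respectively. The round metric attains equality.*

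*(ii) If $\Gamma$ is cyclic of order $p\ge3$, so that $S^3/\Gamma=L(p,1)$, then*
$$\operatorname{sys}(h)\le\frac{4\pi}{\sqrt3\,p}.$$
*For $p\ge4$ equality is attained by a Berger metric, which is not round.*

*Proof.* Apply Proposition 7.1 with $R_0<6$. A finite group is not a nontrivial free product. So one component $N$ of $\hat M$ has fundamental group $\Gamma$. The others are three-spheres by Corollary 7.3, and hence $N\cong S^3/\Gamma$.

By Lemma 7.2, Theorem 3.4 applies to $N$. Diffeomorphic spherical space forms are isometric [dR]. We thus obtain a diffeomorphism $\phi$ from the round $S^3/\Gamma$ to $(N,\hat h)$ for which the mean of $\varrho^2$ is at most $2/R_0$.

Let $v$ be a unit imaginary quaternion and $\ell>0$, with $1\ne e^{\ell v}\in\Gamma$. The curves $t\mapsto e^{tv}x$, $0\le t\le\ell$, project to noncontractible loops, and their flow preserves volume. Averaging over $x\in S^3$ gives
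$$\operatorname{sys}(\hat h)^2\le\frac{\ell^2}{2\pi^2}\int_{S^3}|d\phi(vx)|^2\,dx.\tag{14}$$

In case (i), let $\ell$ be the stated number, which is the systole of the round metric. The corresponding vectors $v$ are the vertices of a regular octahedron, cube or icosahedron. So the average of $|d\phi(vx)|^2$ over them is $|d\phi|^2/3$, which is at most $3\varrho^2$ by (3). Then (14) gives $\operatorname{sys}(\hat h)^2\le6\ell^2/R_0$.

In case (ii), take $\ell=2\pi/p$. By (3), $|d\phi(vx)|^2\le4\varrho^2$, so $\operatorname{sys}(\hat h)^2\le8\ell^2/R_0$.

Letting $R_0\to6$ and $\theta\to0$ proves both inequalities.

For equality in (ii), take the left-invariant metric with $\mathbf i,\mathbf j,\mathbf k$ orthogonal, $|\mathbf i|^2=2$ and $|\mathbf j|=|\mathbf k|=1$. Divide by right multiplication by $e^{2\pi\mathbf i/p}$. The scalar curvature is $4$, and the Hopf fibers of the quotient have length $2\sqrt2\,\pi/p$.

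The geodesic from $1$ with initial velocity $a\mathbf i+y$, $y\perp\mathbf i$, is $e^{t(2a\mathbf i+y)}e^{-ta\mathbf i}$. If $y\ne0$, it returns to its initial fiber only when $t\sqrt{4a^2+|y|^2}\in\pi\mathbb Z$, and its length is then at least $\pi/\sqrt2$. For $p\ge4$ the systole is therefore $2\sqrt2\,\pi/p$. Rescaling to $R=6$ gives $4\pi/(\sqrt3\,p)$. ∎
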